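\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\osc}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[The least singular value of random band matrices]
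{The least singular value of symmetric random band matrices with discrete entries, at every bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Campos, Jenssen, Michelen and Sahasrabudhe, the least singular value of an $n\times n$ random symmetric sign matrix is below $\eps n^{-1/2}$ with probability at most $C\eps+e^{-cn}$. We prove the corresponding theorem for symmetric band matrices of arbitrary bandwidth $d$: the least singular value is below $\eps\sqrt d/n$ with probability at most $C\eps+Cne^{-cd}$. This gives a polynomial lower bound as soon as $d\ge C\log n$, far inside the localized regime. For discrete entries, high probability invertibility had been proved for $d\ge n^\alpha$ with $\alpha>2/3$, without a bound on the inverse.

The result follows from an optimal Wegner estimate. For band matrices in any dimension, with independent subgaussian entries and about $W$ random entries per row, the averaged density of states is bounded uniformly in the size and the bandwidth, down to the scale $e^{-cW}$. We also show that the spectrum is simple with high probability once $W$ exceeds a multiple of the logarithm of the size.
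\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the distance from a random band matrix with discrete entries to the set of singular matrices. We first recall what is known for full matrices. For an $n\times n$ matrix of independent signs, Kahn, Koml\'os and Szemer\'edi \cite{KKS} bounded the singularity probability by $e^{-cn}$, and Tikhomirov \cite{Tik} found the sharp exponential rate. Rudelson and Vershynin \cite{RV} made invertibility quantitative by determining, up to constants, the lower tail of the least singular value $s_{\min}$. The symmetric case took longer. After work of Costello, Tao and Vu \cite{CTV}, Nguyen \cite{Ng}, Vershynin \cite{Ver} and others, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS1,CJMS2} proved
\begin{equation}\label{eq:cjms}
\P\big(s_{\min}(A)\le\eps n^{-1/2}\big)\le C\eps+e^{-cn}
\end{equation}
for symmetric $A$ with i.i.d.\ centered subgaussian entries. The case $\eps=0$ has recently been extended to very general entry laws by Liang, Yu and Yu \cite{LYY}.

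For a band matrix of bandwidth $d$, normalized by $\sqrt d$, the natural form of the question is a \emph{Wegner estimate}: a bound on the expected number of eigenvalues in a very short interval $\cJ$. When the entries have bounded densities, Wegner's averaging argument \cite{Weg} gives $C\sqrt d\,n|\cJ|$; see Schenker \cite{Sch}, who raised the problem of removing the factor $\sqrt d$. The optimal bound $Cn|\cJ|$ was proved for Gaussian entries by Peled, Schenker, Shamis and Sodin \cite{PSSS}, building on \cite{APSSS}; see also \cite{Pch}. Averaging against a density is a basic tool in the study of the localized phase $d\ll\sqrt n$ \cite{Sch,Dro,FZ}, and it is not available for signs. Local laws do apply to discrete entries. They reach intervals of length $d^{-1+o(1)}$ in general \cite{EYY}, and $n^{-1+o(1)}$ in the delocalized phase \cite{ER} (following \cite{YY}), but they stop at the eigenvalue spacing.

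Invertibility of general band matrices with discrete entries was taken up by Han \cite{Han}. Using finite fields, he bounded the singularity probability by $\exp(-cn^{\alpha/2})$ for $d\ge n^\alpha$ and $\alpha>2/3$, for symmetric matrices and for matrices with independent entries. That paper leaves three questions open: whether the probability is $e^{-cd}$, whether invertibility survives in the localized regime $d\ll\sqrt n$, and how large the least singular value is. Our first theorem addresses all three for symmetric matrices.

\begin{theorem}\label{thm:lsv}
Let $K\ge1$ and $1\le d\le n$, and let $|i-j|$ be either the usual or the cyclic distance on $[n]$. Let $S_n=(s_{ij})$ be the symmetric matrix with, for $i\le j$,
\[
s_{ij}=u_{ij}+c_{ij}\quad\text{if }|i-j|\le d,\qquad s_{ij}=0\quad\text{otherwise},
\]
where the $u_{ij}$ are independent uniform signs and the $c_{ij}\in[-K,K]$ are deterministic. Then for all $|E|\le K$ and $\eps\ge0$,
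\[
\P\Big(s_{\min}(S_n-E\sqrt d)\le\eps\frac{\sqrt d}{n}\Big)\le C\eps+Cne^{-cd},
\]
where $C,c>0$ depend only on $K$.
\end{theorem}

For $d=n$ this is a bound of the form \eqref{eq:cjms}. For every $d\ge C\log n$ it shows that $\|S_n^{-1}\|$ is typically $O(n/\sqrt d)$. Nothing changes at $d\approx\sqrt n$. We know of no earlier polynomial lower bound on $s_{\min}(S_n)$ in the range $d\ll\sqrt n$.

\begin{remark}\label{rem:sharp}
The second term and the condition $d\ge C\log n$ are sharp up to the constants. Take $c_{ij}=1$. Each row then vanishes with probability at least $2^{-2d-1}$, and rows at mutual distance greater than $d$ do so independently. So the expected corank is at least $n2^{-2d-1}$, and $S_n$ is singular with probability $1-o(1)$ if $d\le\frac13\log_2n$.
\end{remark}

\begin{remark}\label{rem:shift}
The qualitative result of \cite{Han} allows arbitrary integer shifts and arbitrary integer entries off the band. A quantitative bound needs some restriction, as was observed for i.i.d.\ matrices in \cite{TVs}. For instance, add to a full symmetric sign matrix a huge multiple of the projection onto $(e_1+e_2)^\perp$. One eigenvalue is then arbitrarily close to $(u_{11}+2u_{12}+u_{22})/2$, which vanishes with probability $1/4$.
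\end{remark}

\subsection{Eigenvalue counting for general band matrices}

Theorem \ref{thm:lsv} is a special case of a result in which the geometry of the band plays no role. Write $\cN_H(\cJ)$ for the number of eigenvalues of $H$ in $\cJ$, with multiplicity.

\begin{assumption}\label{ass}
Let $K,W\ge1$ and let $H=M+W^{-1/2}(\xi_{xy})$ be a real symmetric $N\times N$ matrix. The matrix $M$ is deterministic, and each of its rows has Euclidean norm at most $K$. The variables $(\xi_{xy})_{x\le y}$ are independent and centered, with $\E\exp(\xi_{xy}^2/K^2)\le2$. The set $[N]$ is partitioned into blocks with sizes in $[W/K,KW]$ so that
\begin{enumerate}
\item $\E\xi_{xy}^2\ge1$ whenever $x\ne y$ lie in the same block;
\item for each block $I$ there are at most $K$ other blocks $I'$, its \emph{neighbors}, for which $H_{II'}$ is not identically zero.
\end{enumerate}
\end{assumption}

Our main result is the following Wegner estimate.

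\begin{theorem}\label{thm:wegner}
Under Assumption \ref{ass}, every interval $\cJ\subset[-K,K]$ satisfies
\[
\E\,\cN_H(\cJ)\le CN\big(|\cJ|+e^{-cW}\big),
\]
where $C,c>0$ depend only on $K$.
\end{theorem}

The first term cannot be improved, since $N$ eigenvalues have to fit into an essentially bounded interval. The second cannot be improved by Remark \ref{rem:sharp}.

\begin{example}(Band matrices in any dimension)
Cut $[n]$ into $\lceil n/d\rceil$ intervals of nearly equal length. Then $H=S_n/\sqrt d$ satisfies Assumption \ref{ass} with $W=d$ and a larger $K$. Theorem \ref{thm:lsv} is Markov's inequality for $\cN_H([E-\eps/n,E+\eps/n])$, since we may assume $\eps\le1$. Cutting into cubes, we cover in the same way band matrices of range $\ell$ on a box or torus in $\mathbb Z^D$, with $W=\ell^D$.
\end{example}

\begin{example}(Block models)
Place independent $W\times W$ symmetric sign matrices, divided by $\sqrt W$, at the vertices of any graph of bounded degree. Couple adjacent vertices by deterministic matrices of bounded norm, or by independent normalized sign matrices. These are the discrete versions of the block Anderson and Wegner orbital models of \cite{PSSS}.
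\end{example}

We also obtain an estimate of Minami type \cite{Min}. We do not expect its factor $\sqrt W$ to be necessary.

\begin{theorem}\label{thm:minami}
Under Assumption \ref{ass}, every interval $\cJ\subset[-K,K]$ satisfies
\[
\E\big[\cN_H(\cJ)(\cN_H(\cJ)-1)\big]\le C\sqrt W\,N^2\big(|\cJ|^2+e^{-cW}\big).
\]
If $M=0$, then for all $s\ge0$ the probability that two eigenvalues of $H$ are within distance $s$ is at most $C\sqrt WN^2(s+e^{-cW})$. In particular the spectrum is then simple with probability $1-o(1)$ when $W\ge C\log N$.
\end{theorem}

Both theorems rest on a statement about one block. It extends \eqref{eq:cjms} to eigenvalue counts, to non-identical entry laws, and to shifts that are arbitrarily large on a subspace of proportional dimension. Call a symmetric random matrix \emph{admissible} if its entries on and above the diagonal are independent, centered and satisfy $\E\exp(a_{ij}^2/K^2)\le2$, and its off-diagonal entries have variance at least $1$.

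\begin{theorem}\label{thm:block}
For each $K\ge1$ there is $\delta\in(0,\frac1{100})$ with the following property. Let $L\ge1$, let $A$ be an admissible $m\times m$ matrix, and let $\Sigma$ be a deterministic symmetric matrix with at most $\delta m$ eigenvalues outside $[-L,L]$. Then $X=A/\sqrt m-\Sigma$ satisfies
\[
\E\,\cN_X(\cJ)\le Cm\big(|\cJ|+e^{-cm}\big)\qquad\text{for every interval }\cJ\subset[-L,L],
\]
where $C,c>0$ depend only on $K$ and $L$.
\end{theorem}

We now describe the proof and its sources. The restriction $\alpha>2/3$ in \cite{Han} comes from a union bound over null vectors of the whole matrix. We take no such union bound. In Section \ref{sec:band}, a Poisson integral bounds the spectral mass of a block by eigenvalue counts for its Schur complement at real energies. A reduction to single blocks, by a different formula, is also the starting point of \cite{PSSS}. There the shift produced by the rest of the matrix is harmless, because the Gaussian estimate is uniform in the shift. For discrete entries such uniformity is false by Remark \ref{rem:shift}. The key observation is that the randomness of the \emph{neighboring} blocks forces the shift to be bounded outside $\delta m$ directions, whatever happens farther away. A hypothesis of this kind on the shift was used for i.i.d.\ matrices by Jain, Sah and Sawhney \cite{JSS}.

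Section \ref{sec:structure} shows that null vectors of one shifted block have no arithmetic structure. We follow the plan of \cite{CJMS1}: thresholds as in \cite{Tik}, and a second moment bound that uses a joint small ball inequality. We give short new proofs of that inequality and of the second moment bound. We handle the unbounded shift by building nets in the graph of $\Sigma$.

Section \ref{sec:block} turns this into Theorem \ref{thm:block}. As in \cite{Ver,CJMS2}, we study the quadratic form attached to one row, and as in \cite{CJMS2} we use a recursion over minors. The local semicircle law used in \cite{CJMS2} is not available for our shifts. We replace it by a resampling argument that plays the role of non-stationary phase.

\begin{remark}
Symmetry is essential in Section \ref{sec:band}. We do not obtain a polynomial bound for the least singular value of non-Hermitian band matrices. For those, see \cite{JJLO,Han2}.
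\end{remark}

\section{The proof for the band matrix model}\label{sec:band}

We collect standard tools in Section \ref{sec:tools}, and deduce Theorem \ref{thm:wegner} from Theorem \ref{thm:block} in Section \ref{sec:mainarg}.

\subsection{Conventions and standard inequalities}\label{sec:tools}

Unless stated otherwise, $C,c>0$ depend only on $K$ and, where it is present, on $L$. They may change from line to line. We assume that $W$ and $m$ are large, since otherwise all our theorems hold by enlarging $C$. A random vector is \emph{admissible} if its coordinates are independent and centered, with $\E\xi_j^2\ge1$ and $\E\exp(\xi_j^2/K^2)\le2$.

\begin{fact}\label{fact}
Let $A$ be an admissible $m\times m$ matrix and $\xi\in\R^l$ an admissible vector. The constants below depend only on $K$.
\begin{enumerate}
\item For some $C_0\ge1$, $\P(\|A\|>C_0\sqrt m)\le e^{-m}$ and $\P(\|\xi\|>C_0\sqrt l)\le e^{-l}$. No lower bound on the variances is needed here.
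\item (\cite[Corollary 2.4]{RVhw}, after rescaling the coordinates.) For every matrix $B\ne0$ and vector $a$,
\[
\P\big(\|B\xi-a\|\le\tfrac13\|B\|_{\HS}\big)\le2\exp\big(-c\|B\|_{\HS}^2/\|B\|^2\big).
\]
\item (Esseen's inequality.) Every finite positive measure $\mu$ on $\R$ satisfies
\[
\mu([-\eps,\eps])\le C\eps\int_{|\theta|\le1/\eps}|\hat\mu(\theta)|\,d\theta .
\]
\end{enumerate}
\end{fact}

\subsection{The main argument for Theorem \ref{thm:wegner}}\label{sec:mainarg}

For a symmetric matrix $H$ and a set of indices $I$, consider the Schur complement
\[
X_I(z)=H_{II}-z-H_{II^c}(H_{I^cI^c}-z)^{-1}H_{I^cI}.
\]
Its inverse is the $I\times I$ block of $(H-z)^{-1}$. Let $\mu_I(\cJ)=\sum_{x\in I}\mathbf 1_{\cJ}(H)_{xx}$. Summing $\mu_I(\cJ)$ over a partition of the indices gives $\cN_H(\cJ)$.

\begin{lemma}\label{lem:poisson}
For every real symmetric $H$, every $I$, every $E\in\R$ and $\eta>0$,
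\[
\mu_I([E-\eta,E+\eta])\le4\int_\R\frac{\eta}{(t-E)^2+\eta^2}\,\cN_{X_I(t)}([-\eta,\eta])\,dt .
\]
\end{lemma}

\begin{proof}
For $\im z>0$ we have $\im X_I(z)\preceq-\im z$, so the eigenvalues of $X_I(z)$ lie in the lower half plane. Put $G_s=(X_I(z)-s)^{-1}$ and
\[
\Phi(z)=\int_{-\eta}^\eta\im\Tr G_s\,ds .
\]
This harmonic function is the sum of the angles under which $[-\eta,\eta]$ is seen from the eigenvalues of $X_I(z)$. So it is bounded. Its boundary value at $t\in\R$ is $\pi\cN_{X_I(t)}([-\eta,\eta])$, except at the finitely many $t$ where $X_I(t)$ is undefined or has an eigenvalue $\pm\eta$. By the Poisson formula, the integral in the statement equals $\Phi(E+i\eta)$.

Now take $z=E+i\eta$. Then $\|G_0\|\le1/\eta$, $\im G_s\succeq0$, and
\[
\im G_0=(1-sG_0)^*(\im G_s)(1-sG_0).
\]
Hence $\im\Tr G_0\le4\im\Tr G_s$ for $|s|\le\eta$, and $2\eta\im\Tr G_0\le4\Phi(z)$. By the spectral theorem, $\mu_I([E-\eta,E+\eta])\le2\eta\im\Tr G_0$.
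\end{proof}

The next estimate is crude, but it holds for \emph{every} shift.

\begin{lemma}\label{lem:crude}
For every $\beta>0$ there are $\eta_0,c>0$, depending on $\beta$ and $K$, such that the following holds for large $W$. Let $A_1,\dots,A_l$, $l\le K$, be independent admissible matrices with sizes in $[W/K,KW]$. Let $\Sigma'$ be any deterministic symmetric matrix, and $Y=W^{-1/2}\bigoplus_iA_i-\Sigma'$. Then
\[
\P\big(\cN_Y([-\eta_0,\eta_0])>\beta W\big)\le e^{-cW}.
\]
\end{lemma}

\begin{proof}
First let $l=1$, with $Y$ of size $m$. Delete $k=\lceil\eta_0m\rceil$ columns to get a matrix $\tilde Y$. Let $\ell_j$ be the distance from column $j$ of $\tilde Y$ to the span of its other columns. Deleting row $j$ can only decrease this distance. After the deletion, column $j$ is independent of the other columns, whose span has codimension at least $k$. Fact \ref{fact}(2) gives $\P(\ell_j\le\frac13\sqrt{k/W})\le2e^{-ck}$.

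If none of these events occurs, the negative second moment identity \cite[Lemma A.4]{TVK} gives
\[
\sum_is_i(\tilde Y)^{-2}=\sum_j\ell_j^{-2}\le9W/\eta_0 .
\]
Then $\tilde Y$ has at most $9\eta_0W$ singular values in $[0,\eta_0]$, and $Y$ has at most $k$ more. Therefore, for large $W$,
\begin{equation}\label{eq:crude}
\E\,\cN_Y([-\eta_0,\eta_0])\le C\eta_0W,\qquad C=C(K).
\end{equation}

For general $l$, apply Lemma \ref{lem:poisson} to each block of $Y$. The Schur complement onto block $i$ is $W^{-1/2}A_i$ minus a matrix independent of $A_i$. So \eqref{eq:crude} holds again, with a larger $C$. Choose $\eta_0=\beta/(2C)$. The matrix $Y$ is a function of at most $K^2W$ independent half-rows. Changing one of them is a perturbation of rank at most two, and changes the count by at most $4$. The bounded differences inequality finishes the proof.
\end{proof}

Now let $H$ satisfy Assumption \ref{ass}. For a block $I$ put $A_I=(\xi_{xy})_{x,y\in I}$ and write
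\[
X_I(t)=W^{-1/2}A_I-\Sigma_I(t),\qquad\Sigma_I(t)=t-M_{II}+H_{II^c}(H_{I^cI^c}-t)^{-1}H_{I^cI}.
\]
The shift $\Sigma_I(t)$ is independent of $A_I$. We discard the countably many $t$ that are, with positive probability, an eigenvalue of some principal submatrix of $H$.

\begin{lemma}\label{lem:shift}
Let $\delta=\delta(K)$ be as in Theorem \ref{thm:block}. There is $L=L(K)$ such that, for each block $I$ and each remaining $t$ with $|t|\le K+1$, with probability at least $1-e^{-cW}$ the matrix $\Sigma_I(t)$ has at most $\delta|I|/2$ eigenvalues outside $[-L,L]$.
\end{lemma}

\begin{proof}
Let $\partial$ be the union of the neighbors of $I$. Then
\[
\Sigma_I(t)=t-M_{II}+H_{I\partial}Y^{-1}H_{\partial I},
\]
where $Y$ is the Schur complement of $H_{I^cI^c}-t$ onto $\partial$. Condition on everything except the matrices $A_{I'}$ for the neighbors $I'$. Then $Y$ has the form in Lemma \ref{lem:crude}, which we apply with $\beta=\delta/(8K)$. Also $\|M_{II}\|_{\HS}^2+\|H_{I\partial}\|_{\HS}^2\le CW$ with probability $1-e^{-cW}$, by Fact \ref{fact}(1).

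On these events each of $M_{II}$, $H_{I\partial}$, $Y^{-1}$ and $H_{\partial I}$ is the sum of a matrix of rank at most $\beta W$ and a matrix of norm at most $C$. So $\Sigma_I(t)$ is the sum of a matrix of rank at most $4\beta W\le\delta|I|/2$ and a matrix of bounded norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wegner} assuming Theorem \ref{thm:block}]
We may take $\cJ=[E-\eta,E+\eta]$ with $\eta>0$. Fix a block $I$ of size $m$. For $|t|\le K+1$, condition on $\Sigma_I(t)$ and use Lemma \ref{lem:shift}. Theorem \ref{thm:block}, applied to $\sqrt{W/m}\,X_I(t)$ with a larger $L$, gives
\[
\E\,\cN_{X_I(t)}([-\eta,\eta])\le Cm(\eta+e^{-cW}).
\]
Here it matters that $\delta$ does not depend on $L$. For $|t|>K+1$ the count is at most $m$, and the kernel in Lemma \ref{lem:poisson} has mass at most $2\eta$ there. Hence $\E\mu_I(\cJ)\le Cm(\eta+e^{-cW})$. Now sum over the blocks.
\end{proof}

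\section{Arithmetic structure of null vectors of one block}\label{sec:structure}

We measure arithmetic structure by a seminorm of the type used in \cite{TVc,LTV}. For a real random variable $Y$ with an independent copy $Y'$, set
\[
\osc{Y}=\big(1-|\E e^{iY}|^2\big)^{1/2}=\big(\E[1-\cos(Y-Y')]\big)^{1/2}=2^{-1/2}\|e^{iY}-e^{iY'}\|_{L^2}.
\]
The last expression shows that $\osc{Y_1\pm Y_2}\le\osc{Y_1}+\osc{Y_2}$. Also $\osc Y^2\le\min(1,\operatorname{Var}Y)$ and $|\E e^{iY}|\le\exp(-\osc Y^2/2)$. For an admissible vector $\xi$, a deterministic vector $a$ and a set of indices $S$, define
\[
\|a\|_{\xi,S}^2=\sum_{j\in S}\osc{a_j\xi_j}^2 .
\]
We omit $S$ when it is the full index set. This quantity depends only on the law of $\xi$, satisfies the triangle inequality, and obeys $\|a\|_\xi\le K\|a\|$. By Taylor expansion of the cosine,
\begin{equation}\label{eq:smallt}
\osc{t\xi_j}\ge c_0|t|\quad\text{for }|t|\le c_0,\qquad c_0=c_0(K)>0.
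\end{equation}

\begin{definition}
A unit vector $v\in\R^m$ is $\kappa$-\emph{generic} with respect to $\xi$ if
\begin{enumerate}
\item[(G1)] at least $\kappa m$ coordinates satisfy $\kappa\le mv_j^2\le1/\kappa$;
\item[(G2)] $\|\theta v\|_{\xi,T^c}^2\ge\kappa\min(\theta^2,m)$ whenever $|\theta|\le e^{\kappa m}$ and $|T|\le\kappa m$.
\end{enumerate}
Multiples of such vectors, and the zero vector, are also called $\kappa$-generic.
\end{definition}

The structure theorem reads as follows. It fixes the value of $\delta$ in Theorem \ref{thm:block}.

\begin{theorem}\label{thm:structure}
For each $K$ there is $\delta\in(0,\frac1{100})$, and for each $K,L$ there is $\kappa>0$, such that the following holds for large $m$. Let $X=A/\sqrt m-\Sigma$, where $A$ is admissible and $\Sigma$ is a deterministic symmetric matrix with at most $2\delta m$ eigenvalues outside $[-L,L]$. Fix $y\in\R^m$ and the law of an admissible vector $\xi\in\R^m$. With probability at least $1-e^{-\kappa m}$, every $v$ such that $(X-t)v\in\R y$ for some $t\in[-1,1]$ is $\kappa$-generic with respect to $\xi$.
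\end{theorem}

\subsection{Anti-concentration for most vectors}

We begin by showing that a Gaussian vector rarely has a resonance.

\begin{lemma}\label{lem:resonant}
Let $s_0,\alpha\in(0,1)$ and $m/10\le|S|\le m$. Let $\xi\in\R^S$ be admissible and $g\sim N(0,I_S/m)$. For $m$ large in terms of $\alpha$ and $K$,
\[
\P\big(\|g\|\le2\text{ and }\|\theta g\|_\xi^2\le\alpha m\text{ for some }\theta\in[s_0\sqrt m,e^m]\big)\le(C\alpha^{1/40})^m,
\]
where $C$ depends only on $K$ and $s_0$.
\end{lemma}

\begin{proof}
Fix $\theta\ge s_0\sqrt m$ and $j$, and let $\Delta=\xi_j-\xi_j'$. By the Paley--Zygmund inequality, $\P(|\Delta|\ge1)\ge p$ for some $p=p(K)>0$. If $\osc{t\xi_j}\le a$, then by Markov's inequality
\[
\P_\Delta\big(|\Delta|\ge1,\ 1-\cos(t\Delta)\le2a^2/p\big)\ge p/2 .
\]
For fixed $|\Delta|\ge1$ and $t=\theta g_j$, the variable $t\Delta$ is Gaussian with standard deviation at least $s_0$. So $1-\cos(t\Delta)\le2a^2/p$ has probability at most $Ca$. By Fubini's theorem, $t=\theta g_j$ satisfies $\osc{t\xi_j}\le a$ with probability at most $Ca$.

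On the event in the statement, $\|\theta g\|_\xi^2\le4\alpha m$ at some point of a grid of spacing $1$ in $[s_0\sqrt m,e^m]$. At that point at least half of the $|S|$ terms of the sum are at most $80\alpha$. Take a union bound over the grid and over the choice of these terms.
\end{proof}

The \emph{lazy version} of an admissible vector $\xi$ has coordinates $\zeta_j=\chi_j(\xi_j-\xi_j')$, where the $\chi_j$ are independent Bernoulli$(1/2)$ variables. It is admissible with $2K$ in place of $K$, and
\[
|\E e^{it\xi_j}|\le\E e^{it\zeta_j}=1-\tfrac12\osc{t\xi_j}^2 .
\]
Write $e^{-\|x\|^2/2}=\E e^{ig\cdot x}$ with $g$ a standard Gaussian vector. We get the usual comparison \cite{KKS,CJMS2}: for every matrix $B$ and vector $a$,
\begin{equation}\label{eq:lazy}
\E e^{-\|B\xi-a\|^2/2}\le\E e^{-\|B\zeta\|^2/2}.
\end{equation}

In the next two lemmas $\alpha,\gamma\in(0,1)$, and we consider vectors $u$ such that
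\begin{equation}\label{eq:nonres}
\|\theta u\|_\xi^2\ge\min(\gamma\theta^2,\alpha m)\qquad\text{for all }|\theta|\le e^m .
\end{equation}
The constants $C_\gamma$ depend on $K$ and $\gamma$ but \emph{not on $\alpha$}. The first lemma is a form of the negative correlation theorem of \cite{CJMS1}.

\begin{lemma}\label{lem:joint}
There is $c_1=c_1(K)\in(0,1)$ such that the following holds. Let $u\in\R^S$ satisfy \eqref{eq:nonres} and let $\eps\ge e^{-c_1\alpha m}$. Let $Y=(\zeta,\zeta')$ consist of two independent lazy versions of $\xi$, and put
\[
\omega(Y)=\exp\Big(-\frac{(\zeta\cdot u)^2+(\zeta'\cdot u)^2}{2\eps^2}\Big).
\]
Then every orthogonal projection $\Pi$ of rank $k\ge0$ on $\R^S\times\R^S$ satisfies
\[
\E\big[\omega(Y)e^{-\|\Pi Y\|^2/2}\big]\le C_\gamma\eps^2e^{-c_1k}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the characteristic function of $Y$ and put $\|(a,a')\|_*^2=\|a\|_\xi^2+\|a'\|_\xi^2$, so that $0\le\psi\le\exp(-\|\cdot\|_*^2/2)$. The left side equals $\E\psi(a+\Pi g)$, where $a=(g_1u,g_2u)/\eps$ and $g_1,g_2,g$ are independent standard Gaussians. For fixed $a$, Fact \ref{fact}(2) gives
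\[
\E_g\psi(a+\Pi g)=\E\big[e^{ia\cdot Y}e^{-\|\Pi Y\|^2/2}\big]\le3e^{-ck}.
\]
For $0<\tau\le1/2$ we have $\psi\le\psi^{1/2}\psi^\tau$. By the triangle inequality,
\[
\psi(a+\Pi g)^\tau\le\exp\big(-\tfrac\tau4\|a\|_*^2+\tfrac\tau2K^2\|\Pi g\|^2\big).
\]
The Cauchy--Schwarz inequality in $g$ now gives, for small $\tau=\tau(K)$,
\[
\E_g\psi(a+\Pi g)\le(3e^{-ck})^{1/2}(1-2\tau K^2)^{-k/4}e^{-\tau\|a\|_*^2/4}\le2e^{-ck/4}e^{-\tau\|a\|_*^2/4}.
\]
Take $c_1=\min(c,\tau)/4$. By \eqref{eq:nonres},
\[
\E\exp\big(-\tfrac\tau4\|g_1u/\eps\|_\xi^2\big)\le C_\gamma\eps+e^{-\tau\alpha m/4}+\P(|g_1|>\eps e^m)\le C_\gamma\eps,
\]
and the same holds for $g_2$.
\end{proof}

Define the concentration function
\[
\mathcal L(v,\eps)=\sup_w\P\big(\|Av/\sqrt m-w\|\le\eps\big).
\]

\begin{lemma}\label{lem:second}
Let $S\subset J\subset[m]$ with $|S|\le m/5$ and $|J|\ge0.9m$, and put $U=J\setminus S$. Fix $v_S$ satisfying \eqref{eq:nonres} with $\xi=(A_{ij})_{j\in S}$, for every $i\notin S$. Let $c_2=c_1/10$ and $e^{-c_2\alpha m}\le\eps\le1$. Then there is a function $F$ on $\R^U$ such that $\mathcal L(v,\eps)\le F(v_U)$ for all choices of $v_U$ and $v_{J^c}$, and
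\[
\E F(g)^2\le(C_\gamma\eps)^{2m}\qquad\text{for }g\sim N(0,I_U/m).
\]
\end{lemma}

\begin{proof}
We have $\mathcal L(v,\eps)\le e^{m/2}\sup_a\E\exp(-\|Av-a\|^2/2\eps^2)$. Condition on all entries other than those of $A_{S^cS}$ and their mirror images. First integrate over $A_{US}$, which enters only the coordinates of $Av$ in $J$. By \eqref{eq:lazy} those coordinates contribute at most
\[
F_0(v_U)=\E\exp\Big(-\frac{\|Zv_S\|^2+\|Z^{\mathsf T}v_U\|^2}{2\eps^2}\Big),
\]
where $Z$ is the lazy version of $A_{US}$. Then integrate over the rows $(A_{ij})_{j\in S}$ with $i\notin J$. Each contributes at most $C_\gamma\eps$, by \eqref{eq:lazy} and Lemma \ref{lem:joint} with $k=0$. So we may take $F=e^{m/2}(C_\gamma\eps)^{m-|J|}F_0$. It remains to show that $\E F_0(g)^2\le C_\gamma^m\eps^{2|J|}$.

Let $Z'$ be an independent copy of $Z$. The matrix $Y=[Z\ Z']$ has $l=2|S|$ columns and independent rows $Y_i$, $i\in U$. Note that $|U|-l\ge0.3m$. Integrating over $g$, and taking $u=v_S$ in the definition of $\omega$, we find
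\[
\E F_0(g)^2=\E\Big[\det\Big(I+\frac{YY^{\mathsf T}}{m\eps^2}\Big)^{-1/2}\prod_{i\in U}\omega(Y_i)\Big].
\]
Expose the rows one at a time. When the span of the rows accepted so far has codimension $j$ in $\R^l$, accept the next row if its squared distance to this span exceeds $c_1j$, and reject it otherwise. By Lemma \ref{lem:joint}, the conditional expectation of $\omega(Y_i)$ is at most $C_\gamma\eps^2$. That of $\omega(Y_i)\mathbf 1_{\{Y_i\text{ rejected}\}}$ is at most $C_\gamma\eps^2e^{-c_1j/2}$.

Let $\Omega_k$ be the event that the final codimension is $k$. On $\Omega_k$ at least $0.3m$ rows are rejected, each at codimension at least $k$. Summing over the patterns of acceptances,
\[
\E\Big[\mathbf 1_{\Omega_k}\prod_i\omega(Y_i)\Big]\le(2C_\gamma\eps^2)^{|U|}e^{-0.15c_1km}.
\]
On $\Omega_k$ the determinant is at least the principal minor of $YY^{\mathsf T}/(m\eps^2)$ on the accepted rows. This minor is at least
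\[
\prod_{j=k+1}^l\frac{c_1j}{m\eps^2}\ge\frac{c_1^l\,l!}{m^l}\,\eps^{-2(l-k)}\ge C^{-m}\eps^{-2(l-k)}.
\]
Therefore $\E F_0(g)^2\le C_\gamma^m\eps^{2|U|+l}\sum_{k\le l}(\eps^{-1}e^{-0.15c_1m})^k$. Each term of the sum is at most $1$, and $2|U|+l=2|J|$.
\end{proof}

\subsection{Eliminating structured null vectors}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We may assume $y\ne0$. We will find $c_3=c_3(K)>0$ and an exponentially small $\eps_*\ge e^{-c_3m/2}$, depending only on $K,L,m$, such that with probability at least $1-Ce^{-c_3m}$,
\begin{equation}\label{eq:goal}
\text{every unit vector $v$ with }\dist(Xv,\R y)\le\eps_*\text{ is $\kappa$-generic.}
\end{equation}
The theorem follows by applying this to $X-t$, with $L+1$ in place of $L$, for $t$ in an $\eps_*$-net of $[-1,1]$.

We work on the event $\|A\|\le C_0\sqrt m$. For $z=(v,w)\in\R^m\times\R^m$ let
\[
\mathcal E(z,\eps)=\big\{\|A\|\le C_0\sqrt m,\ \|Av/\sqrt m-w\|\le\eps\big\}.
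\]
With $C_1=C_0+2$,
\begin{equation}\label{eq:stable}
\|z-z'\|\le\eps\quad\Longrightarrow\quad\mathcal E(z,\eps)\subset\mathcal E(z',C_1\eps).
\end{equation}

\textbf{Step 1: Vectors close to sparse ones.}
Call a vector \emph{sparse} if it has at most $10\delta m$ nonzero coordinates. For a unit vector $u$, choose $S$ of size $\lceil m/2\rceil$ with $\|u_S\|^2\ge1/2$. Apply Fact \ref{fact}(2) to the linear map $A_{S^cS}\mapsto A_{S^cS}u_S$, conditionally on the other entries. This gives $c_4=c_4(K)\in(0,1)$ with
\[
\mathcal L(u,C_1c_4)\le2e^{-c_4m}.
\]

Let $V$ be spanned by $y$ and the eigenvectors of $\Sigma$ with eigenvalues outside $[-L,L]$. Let $P$ be the projection onto $V^\perp$, so that $\|PX\|\le C_0+L$. Suppose that $\|PXu\|\le c_4$ for a unit vector $u$ supported in a set $T$ of size $\lfloor10\delta m\rfloor$. Then $\mathcal E((u,w),c_4)$ holds with $w=\Sigma u+(1-P)Xu$. The point $(u,w)$ has $\|w\|\le C_0+1$ and lies in the deterministic subspace
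\[
\{(u,\Sigma u+x):u\in\R^T,\ x\in V\},
\]
of dimension at most $12\delta m+1$. The points of this subspace with $\|u\|=1$ and $\|w\|\le C_0+1$ have a $c_4$-net of size $C(K)^{12\delta m+1}$. By \eqref{eq:stable}, some such $u$ and $T$ exist with probability at most
\[
2\binom m{\lfloor10\delta m\rfloor}C(K)^{12\delta m+1}e^{-c_4m}.
\]
We fix $\delta=\delta(K)$ so small that this is at most $e^{-c_3m}$, where $c_3=c_4/2$. Outside this event, every $v$ as in \eqref{eq:goal} has distance at least $\rho=c_4/(4(C_0+L))$ from the sparse vectors. Indeed, otherwise a sparse unit vector $u$ with $\|u-v\|\le2\rho$ would satisfy $\|PXu\|\le\eps_*+c_4/2\le c_4$.

Such a $v$ has more than $10\delta m$ coordinates of size at least $\rho/\sqrt m$, which gives (G1). More generally, let $\|v\|\le2$. All coordinates outside a set $T(v)$ of size at most $\delta m$ are bounded by $2/\sqrt{\delta m}$. So by \eqref{eq:smallt}, with $s_0=c_0\sqrt\delta/2$,
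\begin{equation}\label{eq:smalltheta}
\|\theta v\|_{\xi,S}\ge c_0|\theta|\,\|v_{S\setminus T(v)}\|\qquad\text{for }|\theta|\le s_0\sqrt m,
\end{equation}
for all sets $S$ and all admissible laws. This gives (G2) for $|\theta|\le s_0\sqrt m$.

\textbf{Step 2: Bad vectors are rare in the graph of $\Sigma$.}
Consider the $(m+1)$-dimensional space
\[
\Gamma=\{(v,\Sigma v+ty):v\in\R^m,\ t\in\R\}.
\]
Let $\cZ$ be the set of $(v,w)\in\Gamma$ with $\|v\|=1$, $\|w\|\le C_0+1$, and $v$ at distance at least $\rho$ from the sparse vectors. By Step 1, for each $v$ in \eqref{eq:goal} there is $z=(v,w)\in\cZ$ such that $\mathcal E(z,\eps_*)$ holds. Let $\cZ^+$ be the $(\rho/2)$-neighborhood of $\cZ$ in $\Gamma$. Let $\nu$ be the centered Gaussian measure on $\Gamma$ with covariance $I/m$.

Under $\nu$ the vector $v$ has covariance $R/m$, where $R$ is the upper left block of the projection onto $\Gamma$. As $\Gamma$ contains the graph of $\Sigma$,
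\[
(1+\Sigma^2)^{-1}\preceq R\preceq I .
\]
So at least $k=\lceil(1-2\delta)m\rceil$ eigenvalues of $R$ are at least $(1+L^2)^{-1}$. The sum of the principal $k\times k$ minors of $R$ is therefore at least $(1+L^2)^{-m}$. Choose $J$ of size $k$ with $\det R_{JJ}\ge(2+2L^2)^{-m}$. Since $R_{JJ}\preceq I$,
\begin{equation}\label{eq:density}
\text{the law of $v_J$ under $\nu$ is at most $C^m$ times }N(0,I_J/m).
\end{equation}

Let $b$ be a large constant, to be chosen last, and put $\alpha=b^{-80}$. In the rest of the proof $C$ and $c$ do not depend on $b$. We claim that for $e^{-c_2\alpha m}\le\eps\le1$,
\begin{equation}\label{eq:rare}
\nu\big\{(v,w)\in\cZ^+:\mathcal L(v,\eps)\ge(b\eps/C_1)^m\big\}\le(C/b^2)^m .
\end{equation}
Split $J$ into six sets of nearly equal size. For $(v,w)\in\cZ^+$ we have $\|v_{J\setminus T(v)}\|\ge\rho/2$. So one of the six sets $S$ has $\|v_{S\setminus T(v)}\|\ge\rho/5$. Put $\gamma=(c_0\rho/5)^2$. By \eqref{eq:smalltheta}, the vector $v_S$ satisfies \eqref{eq:nonres} for every row $i\notin S$, unless it lies in one of at most $m$ events of the type in Lemma \ref{lem:resonant}. For the six sets together, these events have Gaussian measure at most $6m(C\alpha^{1/40})^m\le(C/b^2)^m$. If $v_S$ does satisfy \eqref{eq:nonres} for all these rows, Lemma \ref{lem:second} and Chebyshev's inequality bound the Gaussian measure of the relevant $v_U$ by $(C/b^2)^m$. With \eqref{eq:density}, this proves \eqref{eq:rare}.

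\textbf{Step 3: The union bound.}
Let $\eps_j=C_1^{-j}$, let $j_*$ be the largest $j$ with $\eps_j\ge e^{-c_2\alpha m}$, and put $\eps_*=\eps_{j_*}$. For $0\le j\le j_*$ let $\cZ_j$ consist of those $z\in\cZ$ for which $j$ is the least index with
\[
\P(\mathcal E(z,\eps_j))>(b\eps_j)^m .
\]
Take $b>2/\rho$. Then $\cZ_j$ is empty unless $\eps_j<\rho/2$, and in particular unless $j\ge1$. Let $\cZ_*$ consist of the points of $\cZ$ that lie in no $\cZ_j$ and satisfy
\[
\|\theta v\|_{\xi,J}^2\le\alpha m/4\qquad\text{for some }\theta\in[s_0\sqrt m,1/\eps_*].
\]
We give this class the index $j=j_*$.

Each class has two properties. First, each of its points satisfies
\[
\P(\mathcal E(z,C_1\eps_j))\le(bC_1\eps_j)^m,
\]
because $C_1\eps_j=\eps_{j-1}$. Second, its $\eps_j$-neighborhood in $\Gamma$ has $\nu$-measure at most $(C/b^2)^m$. For $\cZ_j$ this follows from \eqref{eq:stable} and from \eqref{eq:rare} at the scale $\eps_{j-1}$. For $\cZ_*$, each point of the neighborhood satisfies $\|\theta v\|_{\xi,J}\le\sqrt{\alpha m}/2+K\le\sqrt{\alpha m}$ for some $\theta$ in the same range. So Lemma \ref{lem:resonant} and \eqref{eq:density} apply.

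A ball in $\Gamma$ of radius $\eps_j/2$ centered in $\cZ$ has $\nu$-measure at least $(c\eps_j)^{m+1}$. So a maximal $\eps_j$-separated subset of the class has at most $(C/b^2)^m(c\eps_j)^{-m-1}$ points. By \eqref{eq:stable}, the probability that $\mathcal E(z,\eps_*)$ holds for some $z$ in the class is at most
\[
(C/b^2)^m(c\eps_j)^{-m-1}(bC_1\eps_j)^m\le(C/b)^m,
\]
where we used $\eps_j\ge e^{-m}$. Fix $b$ so large that this is at most $e^{-2m}$ and that $c_2\alpha\le c_3/2$. There are $O(m)$ classes. Hence, outside an event of probability $e^{-m}$, each $v$ in \eqref{eq:goal} satisfies
\[
\|\theta v\|_{\xi,T^c}^2\ge\alpha m/4-|T|\qquad\text{for }s_0\sqrt m\le|\theta|\le1/\eps_* .
\]
For small $\kappa$ this is the remaining part of (G2).
\end{proof}

\section{The proof for one block}\label{sec:block}

In this section $X=A/\sqrt m-\Sigma$ has size between $0.9m$ and $m$, and $\Sigma$ has at most $\delta m$ eigenvalues outside $[-3L,3L]$. By interlacing, the condition on $\Sigma$ passes to principal submatrices. After multiplication by a bounded factor, Theorem \ref{thm:structure} applies to $X$ and to its submatrices with one index removed. Decreasing $\kappa$, we use $m$ in place of the actual size in the definition of a generic vector.

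\subsection{The quadratic form attached to a row}\label{sec:quad}

Fix an index $x$ and write
\[
X=\begin{pmatrix}X_{xx}&h^{\mathsf T}\\h&X'\end{pmatrix},\qquad h=\frac{\xi+a}{\sqrt m},
\]
where $\xi$ is admissible and independent of $(X_{xx},X')$, and $a$ is deterministic. When $X'$ is invertible, put
\[
Q=(mX')^{-1},\qquad q=(\xi+a)^{\mathsf T}Q(\xi+a)-X_{xx},\qquad v=Q(\xi+a),\qquad r=\|v\| .
\]
Let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of $Q$, and set
\[
\Lambda=1+\|Q\|_{\HS},\qquad\|Q\|_1=\sum_j\sigma_j,\qquad\tau_k^2=\sum_{j\ge k}\sigma_j^2 .
\]

Let $T$ be a random set containing each index independently with probability $\kappa/2$. Let $y_0=(\xi-\xi')\mathbf 1_T$, and let $g$ be a standard Gaussian vector. Genericity will refer to the law of $\xi$. We call $X'$ \emph{typical} if
\begin{itemize}
\item the corresponding submatrix of $A$ has norm at most $C_0\sqrt m$;
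\item the eigenvectors of $X'$ with eigenvalues in $[-1,1]$ are generic;
\item when $X'$ is invertible, each of $Q(\xi+a)$, $Qy_0$ and $Qg$ is generic with conditional probability at least $1-e^{-\kappa m/2}$ given $X'$.
\end{itemize}
By Theorem \ref{thm:structure}, Fubini's theorem and Markov's inequality,
\begin{equation}\label{eq:typical}
\P(X'\text{ is typical})\ge1-Ce^{-\kappa m/2}.
\end{equation}
For the rest of Section \ref{sec:quad} we fix $X_{xx}$ and a typical invertible $X'$ with $\|Q\|\le e^{\kappa m/4}$.

\begin{lemma}\label{lem:decouple}
For $|\theta|\le e^{\kappa m/4}$, $1\le k\le m/4$ and every vector $\ell$,
\begin{align}
|\E e^{i\theta q+i\ell\cdot\xi}|&\le C\big(e^{-c\theta^2\tau_k^2}+e^{-ck}\big),\label{eq:dec1}\\
|\E e^{i\theta q+i\ell\cdot\xi}|&\le C\big(e^{-c\theta^2/m}+e^{-cm}\big).\label{eq:dec2}
\end{align}
Moreover,
\begin{equation}\label{eq:dec3}
\E e^{-r^2}\le C/\Lambda+Ce^{-cm}.
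\end{equation}
\end{lemma}

\begin{proof}
We use the standard decoupling argument, as in \cite{Ver}. Apply the Cauchy--Schwarz inequality in $(T,\xi_{T^c})$, duplicate $\xi_T$, and then integrate over $\xi_{T^c}$ first. The difference of the two phases is affine in $\xi_{T^c}$, with coefficients $2\theta(Qy_0)_j$. Thus
\[
|\E e^{i\theta q+i\ell\cdot\xi}|^2\le\E\exp\big(-\tfrac12\|2\theta Qy_0\|_{\xi,T^c}^2\big).
\]
Outside an event of probability $Ce^{-cm}$ we have $|T|\le\kappa m$ and $\|y_0\|\le m$, and $Qy_0$ is generic. By (G2), the right side is at most $\E e^{-c\theta^2\|Qy_0\|^2}+Ce^{-cm}$.

The matrix $\tilde Q=\min(|Q|,\sigma_k)$ has norm $\sigma_k$, and $\|\tilde Q\|_{\HS}^2\ge\max(k\sigma_k^2,\tau_k^2)$. The vector $y_0/\sqrt\kappa$ is admissible for a larger $K$. By Fact \ref{fact}(2), $\|Qy_0\|\ge\|\tilde Qy_0\|\ge c\tau_k$ with probability at least $1-2e^{-ck}$. This proves \eqref{eq:dec1}.

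The matrix $X'$ has bounded norm on a subspace of dimension at least $m/2$. So $\sigma_j\ge c/m$ for $j\le m/2$, and $\tau_{\lfloor m/4\rfloor}^2\ge c/m$. This gives \eqref{eq:dec2}.

Finally, $e^{-r^2}=\E_ge^{i\sqrt2\,Qg\cdot(\xi+a)}$. Integrating over $\xi$ and using (G2) for $Qg$,
\[
\E e^{-r^2}\le\E e^{-c\|Qg\|^2}+Ce^{-cm}=\det(1+2cQ^2)^{-1/2}+Ce^{-cm}.
\]
The determinant is at least $1+2c\|Q\|_{\HS}^2$.
\end{proof}

Estimate \eqref{eq:dec2} alone would lose a factor $\sqrt m$ in Theorem \ref{thm:block}. To avoid the loss we restrict attention to the region where the gradient $2v$ of $q$ has norm of order one. Define
\[
\Psi(v)=e^{-\|v\|^2}\big(1-e^{-\|v\|^2}\big)^{500},\qquad\varphi(\theta)=\E\big[\Psi(v)e^{i\theta q}\big],\qquad\Theta=m^{0.505}.
\]
The weight $\Psi$ is a fixed linear combination of the functions $e^{-l\|v\|^2}=\E_ge^{i\sqrt{2l}\,g\cdot v}$, and $v$ is affine in $\xi$. So \eqref{eq:dec1} and \eqref{eq:dec2} also bound $|\varphi(\theta)|$. So does \eqref{eq:dec3}, since $0\le\Psi(v)\le e^{-r^2}$.

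\begin{lemma}\label{lem:phase}
If $\|Q\|_1\le m^{0.45}$, then $|\varphi(\theta)|\le C\Lambda^2\theta^{-1.9}$ for $1\le\theta\le\Theta$.
\end{lemma}

\begin{proof}
As $|\varphi|\le1$, we may assume $\theta\ge3\Lambda$. Put $t=\theta^{-1.96}\le1/8$. We resample each coordinate of $\xi$ with probability $t$. This is enough to make the linear part of the phase oscillate, and too little to change anything else.

\textbf{Step 1: Expansion.}
Let $\tilde\xi$ be an independent copy of $\xi$, let $\chi_j$ be independent Bernoulli$(t)$ variables, and set $\Delta_j=\chi_j(\tilde\xi_j-\xi_j)$. Then $\xi+\Delta$ has the law of $\xi$. Let $Q^\circ$ be the off-diagonal part of $Q$. Replacing $\xi$ by $\xi+\Delta$ changes $v$ to $v+Q\Delta$, and changes $q$ to $q+\sum_j\chi_jf_j+R$, where
\[
f_j=2v_j(\tilde\xi_j-\xi_j)+Q_{jj}(\tilde\xi_j-\xi_j)^2,\qquad R=\Delta^{\mathsf T}Q^\circ\Delta .
\]
The gradient and Hessian of $\Psi$ are bounded independently of the dimension. Hence
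\[
\Psi(v+Q\Delta)e^{i\theta R}=\Psi(v)+\nabla\Psi(v)\cdot Q\Delta+i\theta\Psi(v)R+O\big(\|Q\Delta\|^2+\theta^2R^2\big).
\]
The $\Delta_j$ are independent and centered, with variances at most $Ct$. So the error term has expectation at most $C\Lambda^2(t+\theta^2t^2)\le C\Lambda^2\theta^{-1.9}$.

Let $\tilde\E$ denote expectation conditionally on $\xi$, and put
\[
e_j=\tilde\E e^{i\theta\chi_jf_j}=1-t+t\,\tilde\E e^{i\theta f_j},\qquad p_j=e_j^{-1}\,\tilde\E\big[\Delta_je^{i\theta\chi_jf_j}\big].
\]
Note that $|e_j|\ge3/4$. By conditional independence, the three main terms contribute at most $\E|\mathcal M|$, where
\[
\mathcal M=\Big(\prod_je_j\Big)\Big(\Psi(v)+\nabla\Psi(v)\cdot Qp+i\theta\Psi(v)\,p^{\mathsf T}Q^\circ p\Big).
\]

\textbf{Step 2: The polynomial factor.}
Let $p'=p+t\xi$. Since $p_j'=te_j^{-1}\tilde\E[(\tilde\xi_j-\xi_j)(e^{i\theta f_j}-e_j)]$,
\[
|p_j'|\le C\theta(1+|\xi_j|)^3\big(|v_j|+|Q_{jj}|\big).
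\]
Write $Qa=\|Qa\|\hat a$ with $\hat a$ a unit vector. Then $|v_j|\le|(Q\xi)_j|+(r+\|Q\xi\|)|\hat a_j|$. Minkowski's inequality and the subgaussian moment bounds give $\|p'\|\le(1+r)Y_1$ with $\|Y_1\|_{L^4}\le C\theta\Lambda$. The variables $\|Q\xi\|$ and $\|Q^\circ\xi\|$ are $O(\Lambda)$ in $L^4$, and $\xi^{\mathsf T}Q^\circ\xi$ is $O(\Lambda)$ in $L^2$. Substituting $p=p'-t\xi$ and using $\Lambda\le\theta$, we obtain $|\mathcal M|\le\Phi Y_2$, where
\[
\|Y_2\|_{L^2}\le C\theta^6,\qquad\Phi=(1+r)^2\big(\Psi(v)+\|\nabla\Psi(v)\|\big)\prod_j|e_j| .
\]

\textbf{Step 3: The oscillating factor.}
We have $\Phi\le C\min(r^{999},e^{-r^2/2})\prod_j|e_j|$. So $\Phi\le C$ always, and $\Phi\le C\theta^{-8}$ unless $\theta^{-0.01}\le r\le\theta$. Suppose that $r$ lies in this range, that $v$ is generic, and that $\|\xi\|\le C_0\sqrt m$. The last two conditions fail with probability at most $Ce^{-cm}$.

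Let $T_0$ index the $\lfloor\kappa m\rfloor$ largest of the numbers $|Q_{jj}|$. Since $\sum_j|Q_{jj}|\le\|Q\|_1$, we have $|Q_{jj}|\le Cm^{-0.55}$ for $j\notin T_0$. Conditionally on $\xi$, the triangle inequality and the variance bound for $\osc\cdot$ give
\[
\osc{\theta f_j}\ge\osc{2\theta v_j\tilde\xi_j}-C\theta|Q_{jj}|(1+|\xi_j|).
\]
Now use (G2), together with $\theta^{1.98}\le m$ and $\theta^{0.02}=o(m^{0.1})$:
\[
\sum_{j\notin T_0}\osc{\theta f_j}^2\ge\tfrac\kappa2\min(\theta^2r^2,m)-C\theta^2m^{-0.1}\ge c\theta^{1.98}.
\]
Also $|e_j|\le1-t(1-|\tilde\E e^{i\theta f_j}|)\le\exp(-t\osc{\theta f_j}^2/2)$. Hence $\prod_j|e_j|\le\exp(-c\theta^{0.02})\le C\theta^{-8}$. Altogether $\E|\mathcal M|\le C(\theta^{-8}+e^{-cm})\theta^6\le C\theta^{-2}$.
\end{proof}

We now fix the scale $\eta=e^{-\kappa'm}$, where $0<\kappa'\le\kappa/4$ is smaller than the constant $c$ in \eqref{eq:dec2}.

\begin{lemma}\label{lem:integral}
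We have
\[
\int_{|\theta|\le1/\eta}|\varphi(\theta)|\,d\theta\le C\mathcal B,\qquad\mathcal B=\min(\Lambda,m)^{2/3}+m^{1/4}\mathbf 1_{\{\|Q\|_1>m^{0.45}\}} .
\]
\end{lemma}

\begin{proof}
The range $\Theta\le|\theta|\le1/\eta$ contributes $O(1)$ by \eqref{eq:dec2}. For $|\theta|\le\Theta$ there are three cases.

If $\|Q\|_1\le m^{0.45}$, then $\Lambda\le m$. We use \eqref{eq:dec3} for $|\theta|\le\Lambda^{1.6}$ and Lemma \ref{lem:phase} for larger $|\theta|$. The total is at most $C(\Lambda^{0.6}+\Lambda^{0.56})$.

If $\|Q\|_1>m^{0.45}$ and $\Lambda>m^{0.3}$, then \eqref{eq:dec3} bounds the integral by $C\Theta m^{-0.3}\le Cm^{1/4}$.

If $\|Q\|_1>m^{0.45}$ and $\Lambda\le m^{0.3}$, take $k=\lceil m^{0.2}\rceil$. Then $\sum_{j<k}\sigma_j\le m^{0.4}$, so $\tau_k\ge m^{-1/2}\sum_{j\ge k}\sigma_j\ge m^{-0.05}/2$. By \eqref{eq:dec1} the integral is at most $Cm^{0.05}$.
\end{proof}

\subsection{Linear algebraic reductions and eigenvalue counting}

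\begin{proof}[Proof of Theorem \ref{thm:block}]
Let $X_0$ be the matrix in the theorem. For $0\le i\le\lceil\log_2m\rceil+1$ define
\[
D_i=\sup_X\frac{\E\,\cN_X([-\eta,\eta])}{m\eta},
\]
where $X$ ranges over the principal submatrices of $X_0-E$ with $i$ indices removed, and $|E|\le L+im^{-0.4}$. These matrices have the form fixed at the start of this section. It suffices to prove $D_0\le C$, because $\cJ$ is covered by $1+|\cJ|/(2\eta)$ intervals of length $2\eta$ centered in $[-L,L]$.

\textbf{Step 1: Reduction to one row.}
Fix $X$ as in the definition of $D_i$, and an orthonormal eigenbasis of $X$. Let $\cN_x$ be the number of basis vectors $u$ that have eigenvalue in $[-\eta,\eta]$ and satisfy $\kappa\le mu_x^2\le1/\kappa$. By Theorem \ref{thm:structure} and (G1),
\begin{equation}\label{eq:onerow}
\E\,\cN_X([-\eta,\eta])\le\kappa^{-1}\max_x\E\cN_x+me^{-\kappa m}.
\end{equation}
Fix $x$ and use the notation of Section \ref{sec:quad}. By \eqref{eq:typical}, atypical $X'$ contribute at most $Cm\eta$ to $\E\cN_x$. So we condition on $X_{xx}$ and on a typical $X'$. An eigenpair $(\lambda,u)$ of $X$ satisfies
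\begin{equation}\label{eq:eigen}
(X'-\lambda)u_{\{x\}^c}=-u_xh .
\end{equation}

\emph{Suppose that $X'$ has an eigenvalue in $[-2\eta,2\eta]$}, with unit eigenvector $u'$. If $\cN_x\ge1$, then \eqref{eq:eigen} gives $|u_x||h\cdot u'|\le3\eta$, so $|(\xi+a)\cdot u'|\le Cm\eta$. By (G2) and Esseen's inequality this has probability at most $Cm\eta$. Hence the conditional expectation of $\cN_x$ is at most $Cm^2\eta$.

\emph{Suppose that $X'$ has no such eigenvalue.} Then $\|Q\|\le e^{\kappa m/4}$, and $\cN_x\le1$ by interlacing. On $[-\eta,\eta]$ consider
\[
f(s)=s-X_{xx}+h^{\mathsf T}(X'-s)^{-1}h,\qquad f'(s)=1+\|(X'-s)^{-1}h\|^2 .
\]
We have $f(0)=q$ and $\|(X')^{-1}h\|^2=mr^2$. The norm $\|(X'-s)^{-1}h\|$ varies by a factor of at most $3$ on this interval. If $\cN_x=1$, with eigenpair $(\lambda,u)$, then $f(\lambda)=0$. By \eqref{eq:eigen}, $\|(X'-\lambda)^{-1}h\|^2=u_x^{-2}-1$, which is of order $m$. It follows that $c\le r\le C$ and $|q|\le Cm\eta$. In particular $\Psi(v)\ge c$. Apply Esseen's inequality to the law of $q$ weighted by $\Psi(v)$. By Lemma \ref{lem:integral}, the conditional expectation of $\cN_x$ is at most $Cm\eta\,\mathcal B$.

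Set $\mathcal B=0$ when $X'$ is singular. Combining the two cases with \eqref{eq:onerow},
\begin{equation}\label{eq:rec}
\frac{\E\,\cN_X([-\eta,\eta])}{m\eta}\le C\max_x\Big(1+\E\mathcal B+m\,\P\big(\cN_{X'}([-2\eta,2\eta])\ge1\big)\Big).
\end{equation}
As $\mathcal B\le2m$, this already gives $D_i\le Cm$ for every $i$.

\textbf{Step 2: The recursion.}
Let $i\le\lceil\log_2m\rceil$ and $D=D_{i+1}$. Covering by intervals of length $2\eta$,
\begin{equation}\label{eq:minorcount}
\E\,\cN_{X'}([-s,s])\le2Dms\qquad\text{for }\eta\le s\le m^{-0.4}.
\end{equation}
So the last term in \eqref{eq:rec} is at most $Cm^3\eta\le1$.

Let $\lambda_j$ be the eigenvalues of $X'$. Those with $|\lambda_j|>m^{-0.4}$ contribute at most $1$ to $\|Q\|_{\HS}^2$ and at most $m^{0.4}$ to $\|Q\|_1$. Write $\sum'$ for the sum over the others. We apply Markov's inequality, and then \eqref{eq:minorcount} on dyadic scales. For $3\le s\le m$ this gives
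\begin{align*}
\P(\Lambda>s)&\le C\,\E{\sum}'\min\big(1,(sm\lambda_j)^{-2}\big)\le CD/s,\\
\P(\|Q\|_1>m^{0.45})&\le C\,\E{\sum}'\min\big(1,|m^{1.45}\lambda_j|^{-1}\big)\le CDm^{-0.45}\log m .
\end{align*}
Therefore $\E\mathcal B\le C(1+D^{2/3}+m^{-0.1}D)$. For large $m$, \eqref{eq:rec} now yields
\[
D_i\le C+\tfrac12D_{i+1}.
\]
Iterating this $\lceil\log_2m\rceil$ times from the bound $D_i\le Cm$ gives $D_0\le C$.
\end{proof}

This completes the proofs of Theorems \ref{thm:wegner} and \ref{thm:lsv}. It remains to count pairs of eigenvalues, for which we use the interlacing idea of \cite{CGK}.

\begin{proof}[Proof of Theorem \ref{thm:minami}]
We may take $\cJ=[E-\eps,E+\eps]$ with $\eps>0$. Let $H^x$ be $H$ with the index $x$ removed. By interlacing, $\cN_H(\cJ)-1\le\cN_{H^x}(\cJ)$, and so
\begin{equation}\label{eq:pairs}
\cN_H(\cJ)(\cN_H(\cJ)-1)\le\sum_x\mu_{\{x\}}(\cJ)\,\cN_{H^x}(\cJ).
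\end{equation}
Let $I$ be the block containing $x$, let $m=|I|$, and fix $t$ as in Lemma \ref{lem:shift}. Conditionally on $\Sigma_I(t)$, we apply Section \ref{sec:quad} to $X=\sqrt{W/m}\,X_I(t)$. Combine Lemma \ref{lem:shift}, estimate \eqref{eq:typical}, and Theorem \ref{thm:block} for $X'$. With probability at least $1-Ce^{-cW}$, the shift has the required form, $X'$ is typical, and $\|Q\|\le e^{\kappa m/4}$. Neither this event nor $H^x$ depends on the vector $\xi$.

Schur complements can be taken in stages, so $X_{\{x\}}(t)=-\sqrt{m/W}\,q$. On the above event, \eqref{eq:dec2} and Esseen's inequality give
\[
\P_\xi\big(|X_{\{x\}}(t)|\le\eps\big)\le C\sqrt W(\eps+e^{-cW}).
\]
Apply Lemma \ref{lem:poisson} to the set $\{x\}$, treating $|t|>K+1$ as in the proof of Theorem \ref{thm:wegner}. We get
\[
\E\big[\mu_{\{x\}}(\cJ)\,\cN_{H^x}(\cJ)\big]\le C\sqrt W(\eps+e^{-cW})\,\E\,\cN_{H^x}(\cJ)+CNe^{-cW}.
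\]
The matrix $H^x$ satisfies Assumption \ref{ass} with $2K$ in place of $K$. Theorem \ref{thm:wegner} and \eqref{eq:pairs} give the first assertion.

If $M=0$, then Fact \ref{fact}(1), applied to each block and each pair of neighboring blocks, shows that $\|H\|\le C$ with probability at least $1-CNe^{-cW}$. We enlarge $K$ accordingly. For $e^{-cW/2}\le s\le1$, choose $O(1/s)$ intervals of length $2s$ such that any two points of $[-C,C]$ within distance $s$ lie in one of them. Summing the first assertion over these intervals gives the bound $C\sqrt WN^2s$. Smaller values of $s$ follow by monotonicity, and larger ones are trivial.
\end{proof}

\end{document}
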